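\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand\C{\mathbb C}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\TT{\mathbb T}
\newcommand\KK{\mathbb K}
\newcommand\EE{\mathbb E}
\newcommand\FF{\mathbb F}
\newcommand\II{\mathbb I}
\newcommand\JJ{\mathbb J}
\newcommand\BB{\mathbb B}
\newcommand\cO{\mathcal O}
\newcommand\cQ{\mathcal Q}
\newcommand\fM{\mathfrak M}
\newcommand\fN{\mathfrak N}
\newcommand\sZ{\mathsf Z}
\newcommand\sP{\mathsf P}
\newcommand\sM{\mathsf M}
\newcommand\sJ{\mathsf J}
\newcommand\sD{\mathsf D}
\newcommand\bb{\mathbf b}
\newcommand\DT{\mathrm{DT}}
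\newcommand\PT{\mathrm{PT}}
\newcommand\vir{\mathrm{vir}}
\newcommand\Ohat{\widehat{\cO}^{\vir}}
\newcommand\Lhat{\widehat{\Lambda}^{\bullet}}
\newcommand\std{\sqrt{\mathrm{td}}}
\DeclareMathOperator\Perf{Perf}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\Res{Res}
\DeclareMathOperator\CT{CT}
\DeclareMathOperator\rk{rk}
\DeclareMathOperator\ch{ch}

\begin{document}
\title{A magnificent functional equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Nekrasov's $K$-theoretic partition function for curves and surfaces on a projective Calabi--Yau 4-fold whose stack of perfect complexes is orientable. We prove the $\DT$--$\PT_0$ correspondence conjectured by Bae, Kool and Park.

We then show that the normalized partition function is algebraic in the box counting variable $q$, and rational under a parity condition which cannot be dropped. Its expansion at $q=\infty$ counts $\PT_1$ pairs on surfaces interacting with stable pairs on curves. This is a general $\PT_0$--$\PT_1$ correspondence, and for curves it is a symmetry under $q\mapsto q^{-1}$. All results hold for reduced invariants as well.

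The proof turns wall-crossing into a lattice sum of iterated residues, whose expansions at $0$ and $\infty$ are governed by the same quasi-polynomials.
\end{abstract}

\section{Introduction}

\subsection{Counting points}

Write $[x]=x^{1/2}-x^{-1/2}$. The Magnificent Four formula was conjectured by Nekrasov and Piazzalunga \cite{Nek,NP} and proved by Kool and Rennemo \cite{KR}. It evaluates the $K$-theoretic count of points on $\C^4$ as
\[
\mathrm{Exp}\left(\frac{[t_1t_2][t_1t_3][t_2t_3][y]}{[t_1][t_2][t_3][t_4][y^{1/2}q][y^{1/2}q^{-1}]}\right).
\]
The exponent is rational in $q$, has its poles at $q=y^{\pm1/2}$, and is invariant under $q\mapsto q^{-1}$. None of this can be seen on an individual Hilbert scheme.

On a 3-fold, the count of points is the first of a package of statements \cite{MNOP,PT}: points factor out of the count of curves, and what remains is a rational function with a functional equation. The aim of this paper is to establish such a package on compact Calabi--Yau 4-folds, where one counts surfaces as well as curves.

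\subsection{Counting surfaces}

Let $X$ be a connected smooth projective 4-fold with $K_X\cong\cO_X$. \emph{We assume throughout that the stack $\Perf(X)$ of perfect complexes is orientable.} By \cite{CGJ} and \cite[Thm.~13.7]{JU}, this holds if $\int_X\bar a\cup\mathrm{Sq}^2\bar a=0$ for all $a\in H^3(X,\Z)$, where $\bar a$ is the reduction mod 2. In particular it holds if $H^3(X,\Z)=0$.

Let $F$ be a coherent sheaf of dimension $\le2$ and let $s\colon\cO_X\to F$ be a section. Following \cite{BKP1}, the pair $(F,s)$ is
\begin{itemize}
\item a $\DT$ pair if $s$ is surjective;
\item a $\PT_i$ pair, for $i=0,1$, if $F$ has no non-zero subsheaf of dimension $\le i$ and $\operatorname{coker}s$ has dimension $\le i$.
\end{itemize}
When $\dim F\le1$, the $\PT_0$ pairs are the stable pairs of \cite{PT}, and the only $\PT_1$ pair is $F=0$.

Let $K(X)=\pi_0\Perf(X)$ be the Grothendieck group modulo algebraic equivalence, and let $p$ be the class of a point. For $\star\in\{\DT,\PT_0,\PT_1\}$, the pairs of class $v=[F]$ have a projective moduli space $P^\star_v$ with universal complex $\II=[\cO\to\FF]$. It has an Oh--Thomas class \cite{OT} of dimension $\chi(v)-\frac12\gamma^2$, where $\gamma=\ch_2(v)$. This class is zero by convention when $\gamma^2$ is odd.

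Fix a line bundle $L$ on $X$ and a class $\xi\in K^0(X)$ of rank zero. Let $\pi$ be the projection along $X$, and let $\Lhat V=\Lambda_{-1}V\otimes\det(V)^{-1/2}$. Define
\[
N^\star_v=\chi\Big(P_v^\star,\ \Ohat\otimes\Lhat\big(R\pi_*(\FF\otimes L)\,y^{-1}\big)\otimes\det\big(R\pi_*(\FF\otimes\xi)\big)^{1/2}\Big)\in\Q(y^{1/2}).
\]
For $\xi=0$ this is the Nekrasov genus of \cite{BKP2}. For a coset $\bb\in K(X)/\Z p$, put
\[
\sZ^\star_\bb(q)=\sum_{v\in\bb}N_v^\star\,q^{\chi(v)}.
\]
We choose the orientations compatibly with adding points, as explained in Section \ref{sec:or}.

\begin{theorem}[Bae--Kool--Park's conjecture]\label{thm:A}
For every $\bb$, we have
\[
\sZ^{\DT}_\bb(q)=\sZ^{\DT}_0(q)\cdot\sZ^{\PT_0}_\bb(q).
\]
\end{theorem}

Taking $\xi=0$ and summing over all $\bb$ with given $\ch_2$ and $\ch_3$ gives the conjecture for projective 4-folds stated in the introduction of \cite{BKP2}. The series $\sZ_0^{\DT}$ for $\xi=0$ is known \cite{Boj,BKLT}.

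For a curve class $\beta$, write $\xi\cdot\beta=c_1(\xi)\cdot\beta$. We call $(L,\xi)$ \emph{even} if $L\cdot C+\xi\cdot C$ is even for all curves $C\subset X$. For example, $(L,0)$ is even if $L$ is a square. If $L=L_1\otimes L_2$, then $(L,L_1-L_2)$ is even, and the determinant in $N_v^\star$ is the twist used by Nekrasov and Okounkov on 3-folds \cite{NO}.

\begin{theorem}[Rationality]\label{thm:B}
The series $\sZ_\bb^{\PT_0}(q)$ is algebraic over $\Q(y^{1/2})(q)$. If $(L,\xi)$ is even, it is the Laurent expansion of a rational function, and at each pole $q\neq0,\infty$ one of $qy^{\pm1/2}$ is a root of unity. If in addition $L\cdot C+|\xi\cdot C|<0$ for all curves $C$, it is a Laurent polynomial.
\end{theorem}

Without evenness the series need not be rational, see Remark \ref{rmk:odd}.

To describe the expansion at infinity, let $\xi^*=L\otimes\xi^\vee$. Let $v_2$ be the class of a sheaf of dimension $\le1$. On $P^{\PT_1}_{v_1}\times P^{\PT_0}_{v_2}$ we have two universal pairs, and we set $\FF_{12}=\cO-\II_1\otimes\II_2$ in $K$-theory. Define
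\begin{multline*}
N_{v_1,v_2}=\chi\Big(P^{\PT_1}_{v_1}\times P^{\PT_0}_{v_2},\ \Ohat\otimes\Lhat\big(R\pi_*(\FF_{12}\otimes L)\,y^{-1}\big)\\
\otimes\det\big(R\pi_*(\FF_1\otimes\xi+\FF_2\otimes\xi^*)\big)^{1/2}\Big).
\end{multline*}

\begin{theorem}[$\PT_0$--$\PT_1$ correspondence]\label{thm:C}
Suppose $(L,\xi)$ is even. The Laurent expansion of the rational function $\sZ^{\PT_0}_\bb$ at $q=\infty$ is
\[
\sum_{\bb_1+\beta=\bb}\sigma(\bb_1,\beta)\,y^{\xi\cdot\beta/2}\,q^{-L\cdot\beta}\sum_{v_1\in\bb_1,\ v_2\in\beta}N_{v_1,v_2}\,q^{\chi(v_1)-\chi(v_2)}.
\]
Here $\beta\in K(X)/\Z p$ runs over the effective curve classes and zero. Only finitely many $(v_1,\beta)$ contribute. The sign $\sigma(\bb_1,\beta)=\pm1$ compares orientations and is defined in \eqref{eq:sigma}.
\end{theorem}

The term $\beta=0$ is the Laurent polynomial $\sZ^{\PT_1}_\bb$. In the language of \cite{Nek}, the expansion at $q=0$ binds the curves to the D8-brane $\cO_X$, and the expansion at $q=\infty$ binds them to the anti-brane $L^{-1}y$. The surfaces stay on the first brane. When there are no surfaces, the two branes play symmetric roles.

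\begin{corollary}[Functional equation]
If $(L,\xi)$ is even and $\beta$ is a curve class, then
\[
\sZ^{\PT_0}_\beta(q;\xi)=\pm\,y^{\xi\cdot\beta/2}\,q^{-L\cdot\beta}\,\sZ^{\PT_0}_\beta(q^{-1};\xi^*)
\]
as rational functions.
\end{corollary}

\begin{remark}
The virtual class often vanishes when $\gamma$ does not remain a Hodge class under deformations of $X$, and \cite{BKP1} constructs a reduced class for this reason. All three theorems hold for reduced invariants (Section \ref{sec:red}). We do not treat non-compact 4-folds or the vertex form of the conjecture in \cite{BKP2}.
\end{remark}

\subsection{Earlier work}

On Calabi--Yau 3-folds, the DT/PT correspondence and rationality were proved by wall-crossing by Bridgeland \cite{Bri} and Toda \cite{Tod}. See \cite{AJ} for descendents on more general 3-folds, and \cite{BCR} for wall-crossing as re-expansion of rational functions.

On 4-folds, the DT/PT correspondence for curves was conjectured in \cite{CK,CKM}. Special cases for curves and surfaces were proved in \cite{Par,BKP2} by restricting to a divisor. The general relation between $\PT_0$ and $\PT_1$ invariants is posed as a problem in \cite{BKP2}, and special geometries are announced in \cite{BKP1}. Karpov and Thimm \cite{KT} recently proved the primary GW/PT correspondence for curves, which concerns pairs with $\chi(F)\le1$.

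Bojko, Kuhn, Liu and Thimm \cite{BKLT} prove the 4-fold wall-crossing formula conjectured in \cite{GJT}, for categories satisfying a list of hypotheses. They name the conjectures of \cite{BKP2} among the intended applications. We take from them the construction of virtual classes through Jouanolou devices. We prove the wall-crossing formulae we need directly, using a variant of Mochizuki's stability conditions \cite{Moc} and Joyce's Lie bracket \cite{Joy,GJT}. Moving a residue to $0$ and $\infty$, as we do for Theorem \ref{thm:A}, is the rigidity method used on 3-folds in \cite{KLT}. To our knowledge, Theorems \ref{thm:B} and \ref{thm:C} have not been formulated before.

\subsection{Outline}

Section \ref{sec:tools} collects the general tools: virtual classes on smooth covers, orientations, operators on homology, and a lemma on lattice sums. In Section \ref{sec:pairs} we interpolate between $\PT_1$, $\PT_0$ and $\DT$ pairs and construct proper good moduli spaces on the walls. In Section \ref{sec:walls} we show that one family of operators builds both the $\PT_0$ pairs from the $\PT_1$ pairs and the dual stable pairs from the anti-brane. In Section \ref{sec:res} we insert the Nekrasov genus. The two constructions become residues of the same differential forms at two different points, and the theorems follow.

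\subsection{Conventions}

Homology has rational coefficients, and dimensions are complex. We fix a polarization $\cO(1)$ which is the square of a very ample line bundle. For $\dim F\le 2$ we write $\chi(F(m))=r(F)m^2+d(F)m+\chi(F)$. A sheaf $Q$ is \emph{small} if $\dim Q\le1$. Its slope is $\mu(Q)=\chi(Q)/d(Q)\in\Q\cup\{\infty\}$. For $F$ pure of codimension $c$, put $F^D=\mathcal{E}xt^c(F,\cO_X)$.

For families of complexes, $\chi_\pi(\EE,\EE')$ is the $K$-theory class of $R\pi_*R\mathcal{H}om(\EE,\EE')$, and $\chi_\pi(\EE)=\chi_\pi(\cO,\EE)$. Serre duality gives $\chi_\pi(\EE,\EE')^\vee=\chi_\pi(\EE',\EE)$.

Let $z=e^u$ be the weight one character of $\C^*$. For a $K$-theory class $V$, put $e(zV)=\sum_iu^{\rk V-i}c_i(V)$ and
\begin{equation}\label{eq:bracket}
[zV]=[z]^{\rk V}\exp\Big(\sum_{k\ge1}\ch_k(V)\,\partial_u^k\log[z]\Big).
\end{equation}
In each cohomological degree, the exponential is a rational function of $z$ with poles only at $z=1$. It takes the values $e^{\pm c_1(V)/2}$ at $z=\infty,0$. We have
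\[
\ch\Lhat(Vy^{-1})=[yV^\vee],\qquad[z^{-1}V^\vee]=(-1)^{\rk V}[zV],
\]
\begin{equation}\label{eq:Ahat}
e(zV)\,\std(-zV-z^{-1}V^\vee)=[zV].
\end{equation}

\section{Tools}\label{sec:tools}

In this section we set up the formalism. Lemma \ref{lem:lattice} is the source of both rationality and the functional equation.

\subsection{Virtual classes}

A \emph{CY4 structure} on an algebraic stack $\fM$ consists of:
\begin{itemize}
\item a perfect complex $\TT$ of amplitude $[-1,3]$ and even rank, with a symmetric isomorphism $\TT\cong\TT^\vee[-2]$ and an orientation;
\item an obstruction theory $\TT^\vee\to\tau^{\ge-1}\mathbb L_\fM$ for which the intrinsic normal cone is isotropic.
\end{itemize}
If $\fM$ is \'etale over the truncation of a $(-2)$-shifted symplectic derived Artin stack, isotropy is automatic. It can be checked on a smooth cover, and the Darboux theorem \cite[Thm.~2.10]{BBBBJ} reduces it to \cite[Prop.~4.3]{OT}.

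A complex $\KK\oplus\KK^\vee[-2]$ has an orientation \emph{induced by $\KK$}, normalized so that its square root Euler class is $e(\KK)$. This rule is multiplicative in $\KK$, and exchanging the two summands changes the orientation by $(-1)^{\rk\KK}$. Rescaling the symmetric form identifies orientations, and affects neither this rule nor the virtual classes.

A quasi-projective scheme $M$ with a CY4 structure has a class $[M]^\vir$ \cite{OT,Par}. Suppose $\C^*$ acts, and the moving part of $\TT$ on the fixed locus is $\KK\oplus\KK^\vee[-2]$ with the induced orientation. Then
\begin{equation}\label{eq:OTloc}
[M]^\vir=\iota_*\big([M^{\C^*}]^\vir/e(\KK)\big)
\end{equation}
by \cite[Thm.~7.1]{OT} and \cite[Prop.~A.5]{Par}. For projective $M$, \cite[Thm.~6.1]{OT} gives
\begin{equation}\label{eq:RR}
\chi(M,\Ohat\otimes V)=\int_{[M]^\vir}\std(\TT)\ch(V).
\end{equation}

A \emph{chart} of $\fM$ is a smooth map $f\colon Z\to\fM$, where the algebraic space $Z=U/G$ is a free quotient of a quasi-affine scheme of finite type by a reductive group. A $\C^*$-action on a chart is an action on $U$ commuting with $G$, together with a descent of $f$ to $[Z/\C^*]$. The next result is a form of \cite[Sect.~2]{BKLT}. We include a proof.

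\begin{proposition}\label{prop:vir}
Each chart has a class $[Z]^\vir\in H_*^{\mathrm{BM}}(Z)$ of dimension $\frac12\rk\TT+\rk T_f$, with the following properties.
\begin{enumerate}
\item It is compatible with smooth pullback and products. It is the Oh--Thomas class when $f$ is \'etale.
\item Let $\C^*$ act, with fixed loci $Z_i$. Suppose $f|_{Z_i}$ factors through a chart $Z_i\to\fM_i$, the fixed part of $\TT$ is the CY4 structure of $\fM_i$, and the moving part is $\KK_i\oplus\KK_i^\vee[-2]$, compatibly with orientations. Then
\[
[Z]^\vir=\sum_i\iota_{i*}\frac{[Z_i]^\vir}{e(T_f^{\mathrm{mov}})\,e(\KK_i)}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose first that $Z$ is affine, so that vector bundles on $Z$ and on $[Z/\C^*]$ are projective objects. As in \cite[Prop.~4.1]{OT}, represent $f^*\TT$ by a self-dual complex
\[
E^{-1}\to E^0\to E^1\to(E^0)^\vee\to(E^{-1})^\vee.
\]
The cone of the obstruction theory lies in degrees $\le-2$. Hence the connecting map $T_f^\vee[-1]\to f^*\mathbb L_\fM$ lifts uniquely to $f^*\TT^\vee$. Its dual $\delta\colon f^*\TT\to T_f[1]$ is represented by a map $E^{-1}\to T_f$. Since $Z$ has no stabilizers, $E^{-1}$ is a subbundle of $E^0\oplus T_f$. Let $E_Z$ be the quotient, and put
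\[
\TT_Z=[E_Z\to E^1\to E_Z^\vee].
\]
The complexes $\TT_Z^\vee$ and $\mathrm{Cone}(\delta^\vee)$ have the same truncation $\tau^{\ge-1}$, so $\TT_Z^\vee$ is an obstruction theory for $Z$. The associated cone in $E^1$ is pulled back from the intrinsic normal cone of $\fM$, so it is isotropic. Let $[Z]^\vir$ be the resulting Oh--Thomas class.

Intrinsically, $\TT_Z$ is the isotropic reduction of $f^*\TT$ along $\delta$. This depends only on a null-homotopy of the induced form on $T_f^\vee[-3]$. The null-homotopy is unique up to homotopy, because $\Ext^3(T_f^\vee,T_f)=0$. So $[Z]^\vir$ does not depend on choices. A smooth map of affine charts pulls back $E^1$ and the cone, which gives (1) for affine charts.

In general, write $U$ as the complement, in an affine scheme $\overline U$ with the same group actions, of the zero locus of a finite-dimensional invariant space $A$ of functions. Then
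\[
Z'=\{(x,a)\in\overline U\times A:a(x)=1\}/G
\]
is affine, and $\rho\colon Z'\to Z$ is an equivariant torsor under a vector bundle. Define $[Z]^\vir$ by $\rho^*[Z]^\vir=[Z']^\vir$. Two such torsors are dominated by their fibre product, so this is well defined and satisfies (1).

For (2), apply \eqref{eq:OTloc} to $Z'$. Its fixed locus $Z_i'$ over $Z_i$ is a torsor under $T_\rho^{\mathrm{fix}}$. By uniqueness of $\delta$, the fixed part of $\TT_{Z'}$ is the complex constructed from the chart $Z_i'\to\fM_i$. The denominator is $e(T_\rho^{\mathrm{mov}})e(T_f^{\mathrm{mov}})e(\KK_i)$. The first factor cancels, because $Z_i'\subset\rho^{-1}(Z_i)$ is cut out by a regular section of $T_\rho^{\mathrm{mov}}$.
\end{proof}

\subsection{Orientations}\label{sec:or}

Let $\Gamma\subset K(X)$ be the subgroup generated by small sheaves. The Euler form vanishes on $\Gamma\times\Gamma$. For a complex $E$ with class in $\Gamma$, put $\TT_E=R\Hom(E,E)[1]$. For $E$ of rank $\pm1$, let $\TT_E$ be the traceless part of this complex. We only consider components of $\Perf(X)$ of these two kinds on which $\TT_E$ has even rank. Each has two orientations.

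\begin{lemma}\label{lem:split}
For $[B]\in\Gamma$, there is a natural isometry
\[
\TT_{E\oplus B}\cong\TT_E\oplus\TT_B\oplus\KK\oplus\KK^\vee[-2],\qquad\KK=R\Hom(E,B)[1].
\]
For families with constant determinants, it identifies the Atiyah class of $E\oplus B$ with the sum of the Atiyah classes of $E$ and $B$.
\end{lemma}

\begin{proof}
This is clear if $[E]\in\Gamma$. Otherwise, let $c_E$ and $c_B$ be the maps from $R\Gamma(\cO_X)[1]$ to $R\Hom(E,E)[1]$ and $R\Hom(B,B)[1]$ given by the identity. Normalize the form on the source so that $c_E^\dagger c_E=1$, where $\dagger$ denotes the adjoint. Since $\rk B=0$, we have $c_B^\dagger c_B=0$. Using these two equations, one checks that
\begin{equation}\label{eq:isometry}
(a,b)\mapsto\big(a-c_Ec_B^\dagger b,\ b-\tfrac12c_Bc_B^\dagger b\big)
\end{equation}
is an isometry from $c_E^\perp\oplus\TT_B$ onto $(c_E,c_B)^\perp$. Up to sign, $c_B^\dagger$ is the trace. So it kills the Atiyah class of a family with constant determinant.
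\end{proof}

Orientations $o$ and $o'$ of the components of $E$ and $B$, together with the orientation induced by $\KK$, give an orientation $o\cdot o'$ of the component of $E\oplus B$. Scaling $c_B$ to zero connects \eqref{eq:isometry} to the identity, so this product is associative. It is commutative on $\Gamma$, and it is preserved by tensoring with line bundles. The duality $\sD(E)=E^\vee[1]$ exchanges $\KK$ and $\KK^\vee[-2]$, so
\begin{equation}\label{eq:Dor}
\sD(o\cdot o')=(-1)^{\chi(E,B)}\,\sD o\cdot\sD o'.
\end{equation}

Fix $x\in X$ and a hyperplane $\C^3\subset T_xX$. The subalgebra $\Lambda^\bullet\C^3$ of $\Ext^\bullet(\cO_x,\cO_x)=\Lambda^\bullet T_xX$ is maximal isotropic. It induces an orientation $o_p$ of the component of $\cO_x[-1]$.

\begin{lemma}\label{lem:point}
Tensoring with a line bundle fixes $o_p$, and $\sD o_p=o_p^{-1}$. If $o$ orients the component of $Q[-1]$ with $Q$ small, then $o\otimes\cO(1)=o\cdot o_p^{d(Q)}$.
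\end{lemma}

\begin{proof}
For any complex $C$ of vector spaces, $\Lambda^\bullet\C^3\otimes\mathrm{End}(C)$ orients $\cO_x\otimes C$, continuously in $C$. This is compatible with products, since $\Lambda^\bullet\C^3$ has Euler characteristic zero. It is preserved by twists and by $\sD$, which act on $\Ext^1(\cO_x,\cO_x)$ by signs. The complex $\cO_x[-1]\oplus\sD(\cO_x[-1])=\cO_x[-1]\oplus\cO_x[-2]$ deforms to zero through complexes of this form. This proves the first sentence.

Twisting by the square root of $\cO(1)$ sends $o$ to $\pm o\cdot o_p^{d(Q)/2}$. Twisting twice removes the sign.
\end{proof}

We choose orientations $o_v$ of the components $[\cO_X]-v$ such that $o_{v+p}=o_v\cdot o_p$, with $o_0$ the standard orientation of the zero complex $\TT_{\cO_X}$. These are the orientations used in the introduction.

\subsection{Operators}

For a component $c$ as above, let $\mathbb V_c$ be the even homology of $\Perf(X)_c$, tensored with the line spanned by its two opposite orientations. A proper chart of a stack of complexes defines an element of $\mathbb V_c$ which does not depend on the orientation.

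Let $c'\in\Gamma$, $\zeta'\in\mathbb V_{c'}$ and $\zeta\in\mathbb V_c$. Write $\BB$ and $\EE$ for the universal complexes on the two components. Following Joyce \cite{Joy,GJT}, define $\zeta'\cdot\zeta\in\mathbb V_{c+c'}$ by
\begin{equation}\label{eq:op}
\langle\zeta'\cdot\zeta,\phi\rangle=\Res_{u=0}\int_{\zeta'\times\zeta}\phi(\EE\oplus z\BB)\,e\big(z\chi_\pi(\EE,\BB)\big)\,du
\end{equation}
for cohomology classes $\phi$, using the product of orientations. It has dimension $\dim\zeta+\dim\zeta'-1-\chi(c,c')$.

For $\zeta_1,\zeta_2$ with classes in $\Gamma$, we have
\begin{equation}\label{eq:jacobi}
\zeta_1\cdot(\zeta_2\cdot\zeta)-\zeta_2\cdot(\zeta_1\cdot\zeta)=(\zeta_1\cdot\zeta_2)\cdot\zeta.
\end{equation}
Indeed, the two terms on the left are the two iterated residues of one function of $u_1,u_2$, because $\chi_\pi(\BB_1,\BB_2)$ has rank zero. Their difference is computed by the residue along $u_1=u_2$, which is the right hand side. So the operators \eqref{eq:op} span a Lie algebra.

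\begin{lemma}\label{lem:faithful}
Let $L_0$ be a line bundle with $n:=-\chi(L_0,c')>0$, and let $[L_0]$ be its point class. If $\zeta'\cdot[L_0]=0$, then $\zeta'$ acts as zero on every $\mathbb V_c$.
\end{lemma}

\begin{proof}
Say that a cohomology class $\psi$ on the component $c'$ has weight zero if $\psi(z\BB)=\psi(\BB)$. For such $\psi$, put
\[
\phi(\EE)=\psi(\EE\oplus L_0[1])\,c_{n-1}(-\chi_\pi(L_0,\EE)).
\]
If $V$ has rank $n$, then $c_{n-1}(zV)/e(zV)=nu^{-1}+O(u^{-2})$. Hence $\langle\zeta'\cdot[L_0],\phi\rangle=n\langle\zeta',\psi\rangle$, and $\zeta'$ kills all classes of weight zero.

For any $\zeta$ and $\phi$, integrating over $\zeta$ and taking the residue in \eqref{eq:op} gives a class of weight zero. This is because the coefficient of $u^{-1}$ in a Laurent series in $u^{-1}$ is invariant under translation of $u$.
\end{proof}

\subsection{A lattice sum}

Let $R_k=\Q[x_i^{\pm1},(x_i-x_l)^{-1}]$, in variables $x_1,\dots,x_k$. Suppose $\lambda\in\mathbb R^k$ has distinct coordinates. For $g\in R_k$, let $\iota_\lambda g$ be the expansion of $g$ in the region where $|x_i|\gg|x_l|$ whenever $\lambda_i<\lambda_l$. We write $\CT$ for the constant term. The next lemma is in the spirit of Szenes's formulae for Bernoulli sums \cite{Sze}.

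\begin{lemma}\label{lem:lattice}
Let $d_1,\dots,d_k$ be positive integers, let $P$ be a polynomial on $\Z^k$, and let $g\in R_k$. Let $\eta\in\mathbb R^k$ satisfy $\eta_i-\eta_l\notin\Z$ for $i\ne l$. Then
\[
\kappa(a)=\sum_{j\in\Z^k}P(j)\,\CT\Big(\prod_ix_i^{d_ij_i-a_i}\cdot\iota_{j+\eta}g\Big)
\]
is a finite sum for each $a\in\Z^k$, and $\kappa$ is a quasi-polynomial on all of $\Z^k$.
\end{lemma}

\begin{proof}
In the monomials of $\iota_\lambda g$, the total degree is bounded, and the exponent of the variable with largest $\lambda_i$ is bounded below. So in a non-zero term, $\sum d_ij_i$ is bounded and $\max(j_i+\eta_i)$ is bounded above. This leaves finitely many $j$.

We use induction on $k$, and for fixed $k$ on $\deg P$. Write $\kappa=\kappa_{\eta,P}$, and let $e_1$ be the first basis vector. Substituting $j\mapsto j+e_1$ gives
\[
\kappa(a+d_1e_1)-\kappa(a)=\kappa_{\eta+e_1,\Delta P}(a)+\big(\kappa_{\eta+e_1,P}-\kappa_{\eta,P}\big)(a),
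\]
where $\Delta P(j)=P(j+e_1)-P(j)$. The first term is a quasi-polynomial by induction on $\deg P$.

To treat the second, move $\eta$ to $\eta+e_1$ along a segment. This meets the walls $\eta_1-\eta_l\in\Z$ one at a time. Crossing such a wall changes only the terms with $j_1+\eta_1=j_l+\eta_l$. In these, $x_1$ and $x_l$ are adjacent in the ordering and get exchanged. Up to sign, the change is the constant term, in the other variables, of the residue at $x_1=x_l$. Now
\[
\Res_{x_1=x_l}x_1^b\,g\,\frac{dx_1}{x_1}=x_l^b\sum_sb^sg_s,
\]
a finite sum with $g_s\in R_{k-1}$ independent of $b$. Put $b=d_1j_1-a_1$, and recall that $j_1-j_l$ is fixed. The jump is then a finite sum of powers of $a_1$ times sums of the original type in $k-1$ variables, with $d_l$ replaced by $d_1+d_l$ and $a_l$ by $a_1+a_l$. These are quasi-polynomials by induction on $k$.

Thus $\kappa(a+d_ie_i)-\kappa(a)$ is a quasi-polynomial for $i=1$, and likewise for every $i$. It follows that for some $M$, a power of each difference operator in a direction $Me_i$ kills $\kappa$. This means that $\kappa$ is a quasi-polynomial.
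\end{proof}

\section{Pairs}\label{sec:pairs}

In this section we construct the stacks on which wall-crossing takes place. Fix a line bundle $L_0$. A \emph{pair} is now a map $s\colon L_0\to F$ such that $\dim F\le2$ and $C=\operatorname{coker}s$ is small. We write $I=[L_0\to F]$, with $L_0$ in degree zero.

\subsection{Deformations}

The support of a flat family of sheaves $F$ has codimension $\ge2$ in each fibre, so $\det F$ is canonically trivial. We get a map from the stack of pairs to the stack of perfect complexes with determinant $L_0$. For $\PT_i$ pairs it is an open embedding \cite{BKP1}.

\begin{lemma}\label{lem:etale}
This map is \'etale, and $\TT_I$ has amplitude $[-1,3]$.
\end{lemma}

\begin{proof}
We may take $L_0=\cO_X$. Let $Z$ be the support of $F$, and apply local cohomology along $Z$ to the triangle $F^\vee\to\cO_X\to I^\vee$. The first two terms then lie in degrees $\ge2$. The map on $\mathcal H^2$ is the composition
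\[
\mathcal{E}xt^2(F,\cO_X)\to\mathcal{E}xt^2(\operatorname{im}s,\cO_X)\to\mathcal H^2_Z(\cO_X).
\]
The first map is injective because $C$ is small. The second is injective because $\mathcal{E}xt^1(-,\cO_X)$ vanishes on sheaves supported on $Z$. Hence $R\Gamma_Z(I^\vee)$ lies in degrees $\ge2$. By d\'evissage, the same holds for any deformation $I_A$ of $I$ over an Artin local ring $A$.

Away from $Z$, the complex $I_A$ is a line bundle. A trivialization of $\det I_A$ therefore gives a map $I_A\to\cO$ away from $Z$, and this extends uniquely over $Z$. Its cone restricts to $F$ on the closed fibre, so it is an $A$-flat sheaf. This construction is inverse to the given map on deformation groupoids, which proves the first claim.

There is a triangle $R\Hom(I,F)\to\TT_I\to R\Hom(F,\cO_X)[2]$. So $\TT_I$ lies in degrees $\ge-1$, and duality gives the upper bound.
\end{proof}

By \cite{PTVV}, stacks of pairs thus have CY4 structures with complex $\TT_I$, whenever its rank is even. So do stacks of small sheaves $Q$, which we regard as complexes $Q[-1]$.

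\subsection{Stability}

For $t\in\Q$ put $\theta_t=\chi-td$, and put $\theta_\infty=-d$.

\begin{definition}
A pair is \emph{$t$-semistable} if
\begin{enumerate}
\item[(i)] $\theta_t(Q)\le0$ for all small subsheaves $Q\subset F$, and
\item[(ii)] $\theta_t(Q)\ge0$ for all quotients $Q$ of $C$.
\end{enumerate}
It is \emph{$t^-$-stable} if moreover (i) is strict for $Q\neq0$, and \emph{$t^+$-stable} if moreover (ii) is strict for $Q\ne0$.
\end{definition}

Thus $\infty^+$-stable means $\DT$, and $\infty^-$-stable means $\PT_0$. We call $t\in\Q$ a \emph{wall} for $v$ if some $t$-semistable pair of class $v$ fails to be $t^+$-stable or $t^-$-stable.

\begin{lemma}\label{lem:bounds}
\begin{enumerate}
\item The $t$-semistable pairs with given Hilbert polynomial form a bounded family.
\item For $\PT_1$ pairs with $r$ fixed and $d$ bounded above, $d$ is bounded below and $\chi$ is bounded above. Those with given Hilbert polynomial form a bounded family.
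\item Each $v$ has finitely many walls, and stability is constant between them. It is $\PT_1$-stability for $t\ll0$ and $\PT_0$-stability for finite $t\gg0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For quotients of a fixed coherent sheaf, each coefficient of the Hilbert polynomial is bounded below in terms of the higher ones. This follows from Gotzmann's description of Hilbert polynomials, after degenerating to monomial submodules. Applied to $\operatorname{im}s$, it shows that $d(C)$ is bounded, and that $\chi(C)$ is bounded above, once the Hilbert polynomial of $F$ is fixed.

(1) We only use (ii). It bounds $\chi(C)$ below. So $\operatorname{im}s$ has finitely many possible Hilbert polynomials and lies in a bounded family. By (ii) again, the Harder--Narasimhan factors of $C$ have finitely many possible Hilbert polynomials, so $C$ lies in a bounded family too. Hence so does $F$.

(2) The lower bound on $d$ follows from the one for $\operatorname{im}s$. The sheaves $\operatorname{im}s$ are pure quotients of $L_0$ with bounded slope, so they form a bounded family by Grothendieck's lemma \cite[Lem.~1.7.9]{HL}. We have $F^D\subset(\operatorname{im}s)^D$, with a small quotient of degree at most $d(C)$. The Euler characteristic of this quotient is bounded below, so $\chi(F^D)$ is bounded above. The sheaf $F^D$ is Cohen--Macaulay, and $F\subset F^{DD}$ has finite colength. By Serre duality, $\chi(F)\le\chi(F^{DD})=\chi(F^D)$.

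Now fix the Hilbert polynomial. For a quotient $Q$ of $C$, the kernel of $F\to Q$ is again a $\PT_1$ pair, so $\chi(Q)$ is bounded below. Hence (ii) holds for some fixed $t$, and the proof of (1) applies.

(3) A pair is semistable on a closed interval of values of $t$. Its endpoints are the largest slope of a small subsheaf of $F$ and the smallest slope of a quotient of $C$. These sheaves have bounded degree, so the walls are discrete.

If the pair is $t$-semistable with $t\gg0$ finite, then $t\,d(C)\le\chi(C)$ forces $d(C)=0$, and the pair is $\PT_0$. Suppose instead that $t\ll0$ and that the maximal small subsheaf $T\subset F$ is non-zero. Then $\chi(T)\le t$, and the $\PT_1$ pair $F/T$ contradicts (2). Finally, $\PT_0$ and $\PT_1$ pairs form bounded families, so the finite endpoints of their intervals are bounded.
\end{proof}

Let $\fM_v^t$ be the stack of $t$-semistable pairs of class $v$. Semistability is open, by Grothendieck's lemma and properness of relative Quot schemes. Let $\fN_\alpha$ be the stack of semistable small sheaves of class $\alpha\neq0$. By boundedness, both stacks are quotients of quasi-projective schemes with linearized actions of general linear groups. Passing to the $\C^*$-bundle of the linearization, they are also quotients of quasi-affine schemes by reductive groups.

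\subsection{Properness}

Let $\mathcal A$ be the abelian category of triples $(U,F,U\otimes L_0\to F)$, with $U$ a vector space and $F$ quasi-coherent. Fix $v$ and $t$. On triples with $\dim F\le 2$, define an additive function with values in the lexicographically ordered group $\Q^2$ by
\[
\varrho(U',F')=\bar\varrho(F')-\dim U'\cdot\bar\varrho(v),\qquad\bar\varrho=(-r,\theta_t).
\]
A triple $(\C,F,s)$ of class $v$ is a $t$-semistable pair if and only if $\varrho\le0$ on all its subobjects. The semistable objects with $\varrho=0$ form an abelian category $\mathcal A_t$. Its objects with $U=0$ are the semistable small sheaves of slope $t$.

\begin{proposition}\label{prop:proper}
The stack $\fM_v^t$ has a proper good moduli space.
\end{proposition}

\begin{proof}
We use \cite[Thm.~7.23]{AHLH}. Consider a locally noetherian cocomplete $\C$-linear abelian category whose stack of objects is algebraic and locally of finite type. The theorem says that the semistable locus for an additive function such as $\varrho$ has a separated good moduli space, provided it is open and quasi-compact. In $\mathcal A$, this locus is $\fM_v^t\times B\C^*$.

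By \cite[Thm.~A]{AHLH}, it remains to check the existence part of the valuative criterion. We adapt Langton's argument \cite{Lan}. Let $R$ be a discrete valuation ring with uniformizer $\varpi$, fraction field $K$ and algebraically closed residue field $k$. Let $(F_K,s)$ be a $t$-semistable pair over $K$.

A \emph{model} is a coherent subsheaf $F\subset F_K$ on $X_R$ which generates $F_K$, contains the image of $s$, and has cokernel $C$ with $C_k$ small. Start with any coherent $F$ satisfying the first two conditions. Replace it by the preimage of the part of $C$ supported on the closure of $\operatorname{Supp}C_K$. This gives a model with $\dim C_k\le\dim C_K$, which settles the case $t=\infty$.

Let $t$ be finite and fix a model $F$. Sums and intersections of models are models. Define the height of a model $F'$ by
\[
\mathrm{ht}(F')=\theta_t\big((F+F')/F\big)-\theta_t\big(F/(F\cap F')\big),
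\]
where $\theta_t$ is extended additively to sheaves killed by a power of $\varpi$. We claim that the height is bounded above.

Let $B=(F+F')/F$, and let $B_i\subset B$ be the kernel of $\varpi^i$. Multiplication by powers of $\varpi$ identifies the sheaves $B_{i+1}/B_i$ with a decreasing chain of small subsheaves of $F_k$. Small subsheaves of $F_k$ with $\theta_t>0$ have finitely many Hilbert polynomials. Suppose one of these polynomials occurs $e$ times in the chain, starting at step $i$. The corresponding subsheaves are then equal, so $B_{i+e}/B_i$ is a subsheaf of $F/\varpi^eF$ which is flat over $R/\varpi^e$. Its quotient is flat as well. This gives an $R/\varpi^e$-point of a relative Quot scheme of $F$. By (i), that Quot scheme has empty generic fibre, so it is killed by a fixed power of $\varpi$. Hence $e$ is bounded, and $\theta_t(B)$ is bounded above independently of $F'$.

Next let $B=F/(F\cap F')$. The sheaves $\varpi^iB/\varpi^{i+1}B$ form a chain of quotients of $C_k$. The same argument, with (ii) and Quot schemes of $C$, shows that $\theta_t(B)$ is bounded below. This proves the claim.

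Heights lie in a discrete subset of $\Q$, so some model $F'$ has maximal height. A subsheaf of $F'_k$ violating (i) would give a higher model inside $\varpi^{-1}F'$. A quotient violating (ii) would give a higher model as its kernel. So $F'_k$ is $t$-semistable.
\end{proof}

\section{Walls}\label{sec:walls}

In this section we prove the wall-crossing formulae. Let $\sP^{t\pm}_v$ be the class in $\mathbb V_{[L_0]-v}$ of the moduli space of $t^\pm$-stable pairs, whose properness is part of Lemma \ref{lem:master}. Put $\sP^{t\pm}=\sum_v\sP^{t\pm}_v$. Identities between such sums are read class by class.

\subsection{The master space}

Fix $t$ and $v$. Choose $m$ so that all sheaves $F$ occurring in $\fM_v^t$ are $m$-regular. For a pair $E=(F,s)$, put $V(E)=H^0(F(m))$. Subquotients of $E$ in $\mathcal A_t$ are direct summands of other objects of $\fM_v^t$, so $V$ is exact on them. Write $\nu(\cdot)=\dim V(\cdot)$ and $\nu=\nu(v)$. In this subsection, $Q$ denotes a non-zero object of $\mathcal A_t$ with $U=0$.

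Let $M_v^\ell$ parametrize $E\in\fM_v^t$ with an $\ell$-dimensional subspace $W\subset V(E)$, such that
\begin{enumerate}
\item[(a)] $V(Q)\cap W=0$ for every subobject $Q\subset E$;
\item[(b)] $W\to V(Q)$ is non-zero for every quotient $E\to Q$.
\end{enumerate}
Then $M_v^0$ is the space of $t^+$-stable pairs, and $M^\nu_v$ is the space of $t^-$-stable pairs.

For $0\le\ell<\nu$, consider flags $W'\subset W\subset V(E)$ of dimensions $\ell$ and $\ell+1$. Put $\mathcal L=W/W'$. The master space $\mathbb M$ parametrizes such flags together with a point $[a:b]\in\mathbb P(\mathcal L\oplus\C)$, subject to the following conditions:
\begin{itemize}
\item $W'$ satisfies (a), and $W$ satisfies (b);
\item if $a=0$ then $W'$ satisfies (b), and if $b=0$ then $W$ satisfies (a).
\end{itemize}

\begin{lemma}\label{lem:master}
The spaces $\mathbb M$ and $M_v^\ell$ are proper charts of $\fM^t_v$.
\end{lemma}

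\begin{proof}
The stack of all $(E,W',W,[a:b])$ is smooth and projective over $\fM_v^t$. It carries the relatively ample $\Q$-line bundle
\[
\det V\otimes(\det W')^{-\nu-1}\otimes\mathcal L^{-1/2}\otimes\cO_{\mathbb P}(\nu).
\]
Write $\fM_v^t=[Y/\mathrm{GL}_\nu]$. Then $Y$ is affine over the good moduli space. So relative GIT applies, as does the Hilbert--Mumford criterion \cite{GHH}. One-parameter subgroups with a limit in $\fM_v^t$ are filtrations of $E$ in $\mathcal A_t$. Their weights are sums over the steps, so it is enough to test subobjects and quotients $Q$.

Such a $Q$ inherits subquotients of $W'$, of $\mathcal L$, and of the line $[a:b]$. Call their dimensions $w$, $\delta$ and $\lambda$. Thus $\lambda=1$ exactly when $\delta=1$ and either $Q$ is a subobject with $b=0$ or $Q$ is a quotient with $a\ne0$. Semistability requires
\[
-\nu(Q)+(\nu+1)w+\tfrac12\delta+\nu\lambda
\]
to be $\le0$ on subobjects and $\ge0$ on quotients. This number is positive if $w+\lambda>0$, and negative otherwise. Hence semistable points are stable, and they are exactly the points of $\mathbb M$.

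The stabilizer of such a point is finite. It is also open in an affine subspace of $\mathrm{End}(F)$, so it is trivial. Thus $\mathbb M$ is an algebraic space, projective over the good moduli space. It is proper by Proposition \ref{prop:proper}, and a chart by construction. For $M_v^\ell$, use $\det V\otimes(\det W)^{-\nu-1}$ in the same way.
\end{proof}

For $\mu(\alpha)=t$, let $\mathrm{JS}_\alpha$ parametrize $Q\in\fN_\alpha$ with a vector $a\in V(Q)$ which is not in $V(Q')$ for any proper subobject $Q'$ in $\mathcal A_t$. This is a chart of $\fN_\alpha$ with relative tangent bundle $V$. It is proper, being the space of $t^+$-stable pairs of class $\alpha$ for $L_0=\cO(-m)$.

Let $\sJ_\alpha\in\mathbb V_{-\alpha}$ be the image of $e(V/\cO a)\cap[\mathrm{JS}_\alpha]^\vir$. It has dimension 1. Let $\sM_v^\ell$ be the image of $e(\Hom(W,V/W))\cap[M_v^\ell]^\vir$, and put $\sM_v^\ell=0$ for $\ell>\nu(v)$.

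\begin{proposition}\label{prop:rec}
For $0\le\ell<\nu$, we have
\[
(\nu-\ell)\,\sM_v^\ell-(\ell+1)\,\sM_v^{\ell+1}=\sum_{\mu(\alpha)=t}\sJ_\alpha\cdot\sM^\ell_{v-\alpha}.
\]
\end{proposition}

\begin{proof}
Let $\C^*$ act on $\mathbb M\subset\mathbb P(z^{-1}\mathcal L\oplus\cO)$. Let $T_{\mathrm{Fl}}$ be the relative tangent bundle of the flag bundle. For any class $\phi$, the integral of $\phi(\II)e(T_{\mathrm{Fl}})$ over $[\mathbb M]^\vir$ is a polynomial in $u$. So the residues of the contributions in Proposition \ref{prop:vir}(2) sum to zero. There are three kinds of fixed loci.

The locus $a=0$ is a $\mathbb P^{\nu-\ell-1}$-bundle over $M_v^\ell$, with normal bundle $z^{-1}\mathcal L$. Its residue is $-(\nu-\ell)\langle\sM_v^\ell,\phi\rangle$.

The locus $b=0$ is a $\mathbb P^\ell$-bundle over $M_v^{\ell+1}$, with normal bundle $z\mathcal L^{-1}$. Its residue is $(\ell+1)\langle\sM_v^{\ell+1},\phi\rangle$.

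At a fixed point with $ab\neq0$, the torus acts on $(E,W',W)$, with weight one on $\mathcal L$. A weight space of $E$ of non-zero weight is both a subobject and a quotient $Q$. By (a) and (b), $V(Q)$ misses $W'$ and meets $W$. So the weight is one, and we have
\[
E=E'\oplus zQ,\qquad W'\subset V(E'),\qquad W=W'\oplus\C a,\qquad a\in V(Q),
\]
where we normalize $b=1$.

The conditions defining $\mathbb M$ imply that $(E',W')\in M^\ell_{v-\alpha}$ and $(Q,a)\in\mathrm{JS}_\alpha$. Conversely, assume the latter. Then (a) for $W'$ follows by projecting a subobject to $E'$, and (b) for $W$ follows by restricting a quotient map to the two summands. The weight decomposition works in families, so these fixed loci are the products $M^\ell_{v-\alpha}\times\mathrm{JS}_\alpha$.

By Lemma \ref{lem:split}, the fixed part of $\TT$ is the CY4 structure of $\fM^t_{v-\alpha}\times\fN_\alpha$. The moving part is induced by $\KK$, of class $z\chi_\pi(\II',\cQ)$. The moving part of $T_{\mathrm{Fl}}$ cancels against $T_f^{\mathrm{mov}}$. Its fixed part is $\Hom(W',V(E')/W')\oplus V(Q)/\C a$. Comparing with \eqref{eq:op}, the residue is $\langle\sJ_\alpha\cdot\sM_{v-\alpha}^\ell,\phi\rangle$.
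\end{proof}

\subsection{One wall}

The recursion is a differential equation in disguise. Put
\[
\sM_v(\tau)=\sum_\ell(1-\tau)^\ell\,\tau^{\nu(v)-\ell}\,\sM_v^\ell.
\]
Then $\sM_v(0)=\sP_v^{t-}$ and $\sM_v(1)=\sP_v^{t+}$. Proposition \ref{prop:rec} says that
\begin{equation}\label{eq:ode}
\frac{d}{d\tau}\sM_v(\tau)=\sum_{\mu(\alpha)=t}\tau^{\nu(\alpha)-1}\,\sJ_\alpha\cdot\sM_{v-\alpha}(\tau).
\end{equation}

\begin{proposition}\label{prop:wall}
There are classes $\epsilon_\alpha\in\mathbb V_{-\alpha}$ of dimension 1, for $\alpha$ of finite slope with $\fN_\alpha\neq\emptyset$, with the following properties. Write $\epsilon^t=\sum_{\mu(\alpha)=t}\epsilon_\alpha$.
\begin{enumerate}
\item For all $L_0$ and $t\in\Q$, we have $\sP^{t+}=\exp(\epsilon^t)\,\sP^{t-}$.
\item On classes with $r=0$, we have $\sD_*\sP^{t+}=\exp(-\epsilon^{-t})\,\sD_*\sP^{t-}$.
\item Tensoring with $\cO(1)$ sends $\epsilon_\alpha$ to $\epsilon_{\alpha(1)}$.
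\end{enumerate}
\end{proposition}

\begin{proof}
By the Magnus expansion \cite{Mag}, the solution operator of \eqref{eq:ode} from $\tau=0$ to $\tau=1$ is the exponential of a Lie series in the operators $\sJ_\alpha$. By \eqref{eq:jacobi}, the part of degree $\alpha$ of this series is the operator of a class $\epsilon_\alpha^{(m)}$ of dimension 1. This class does not depend on $L_0$ or $v$. So (1) holds with the $\epsilon_\alpha^{(m)}$, in any given class, for $m\gg0$.

We show by induction on $d(\alpha)$ that the operator of $\epsilon_\alpha^{(m)}$ does not depend on $m\gg0$. Take $v=\alpha$, and choose $L_0$ with $\chi(L_0,\alpha)>0$. There are no $t^-$-stable pairs for which $F\neq0$ is small of slope $t$. So (1) says that $\sP_\alpha^{t+}$ equals $\epsilon_\alpha^{(m)}\cdot[L_0]$ plus terms involving classes of smaller degree. Now apply Lemma \ref{lem:faithful}.

By construction, tensoring with $\cO(1)$ sends $\epsilon_\alpha^{(m)}$ to $\epsilon_{\alpha(1)}^{(m-1)}$. So we may choose representatives for $0\le\mu(\alpha)<1$ and extend them by (3).

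For (2), the sheaves $F$ are pure and small, and $F\mapsto F^D$ is exact and preserves flat families. Repeat the argument above in the opposite category of $\mathcal A_t$, with $V(E)=H^0(F^D(m))$ and with $\sD\II$ in place of $\II$. The summands that split off at fixed points are $\sD(G[-1])=G^D[-1]$, where $G^D$ is semistable of slope $-t$. So the classes that occur are the same $\sJ_\alpha$, with $\mu(\alpha)=-t$. Subobjects and quotients have been exchanged, so $\ell=0$ now gives $t^-$-stability and $\ell=\nu$ gives $t^+$-stability. We obtain $\sD_*\sP^{t-}=\exp(\epsilon^{-t})\,\sD_*\sP^{t+}$.
\end{proof}

\subsection{All walls}

\begin{proposition}\label{prop:all}
For $L_0=\cO_X$, we have
\begin{equation}\label{eq:brane}
\sP^{\PT_0}=\prod_{t\in\Q}\exp(\epsilon^t)\ \sP^{\PT_1},
\end{equation}
where operators of smaller slope act first. For $L_0=L$ and classes with $r=0$, we have
\begin{equation}\label{eq:antibrane}
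\sD_*\sP^{\PT_0}=\prod_{t\in\Q}\exp(-\epsilon^t)\ [\sD L],
\end{equation}
where operators of larger slope act first. In each class, only finitely many terms are non-zero.
\end{proposition}

\begin{proof}
Consider a non-zero term $\epsilon_{\alpha_k}\cdots\epsilon_{\alpha_1}\cdot\sP_{v_1}^{\PT_1}$ of class $v$. We have $\ch_2(v_1)=\ch_2(v)$ and $d(v_1)\le d(v)$, and the virtual dimension $\chi(v_1)-\frac12\gamma^2$ is non-negative. By Lemma \ref{lem:bounds}(2), there are finitely many such $v_1$. In particular $\sum d(\alpha_i)$ is bounded.

The class $\epsilon_{\alpha_1}\cdot\sP^{\PT_1}_{v_1}$ has dimension $\chi(v_1)+\chi(\alpha_1)-\frac12\gamma^2\ge0$. This bounds $\mu(\alpha_1)$ below, and hence all slopes. Since $\sum\chi(\alpha_i)$ is determined, there are finitely many terms.

Truncate the product in \eqref{eq:brane} to slopes $\le t$. In each class, the result agrees with $\sP^{t+}$ for $t\ll0$. By Proposition \ref{prop:wall}(1) and induction on $d(v)$, it has the same jumps as $\sP^{t+}$. Lemma \ref{lem:bounds}(3) now gives \eqref{eq:brane}.

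The proof of \eqref{eq:antibrane} is the same, using Proposition \ref{prop:wall}(2). This time $\epsilon_{\alpha_1}\cdot[\sD L]$ has dimension $-\chi(\alpha_1\otimes L)$, which bounds all slopes above.
\end{proof}

\section{Residues}\label{sec:res}

In this section we prove the main theorems. For a family $\EE$ of rank one, write $\FF=\cO-\EE$ and put
\[
\Theta(\EE)=\std(-\chi_\pi(\EE,\EE))\,\big[y\chi_\pi(\FF,L^{-1})\big]\,\det\big(\chi_\pi(\FF\otimes\xi)\big)^{1/2}.
\]
By \eqref{eq:RR}, we have $N_v^\star=\langle\sP_v^\star,\Theta\rangle$ for $L_0=\cO_X$. Write the class of $\BB$ as $-\cQ$. By \eqref{eq:Ahat},
\begin{equation}\label{eq:add}
\Theta(\EE\oplus z\BB)\,e\big(z\chi_\pi(\EE,\BB)\big)=\Theta(\EE)\,\Omega(\EE,\cQ,z),
\end{equation}
where
\[
\Omega(\EE,\cQ,z)=\std(-\chi_\pi(\cQ,\cQ))\,\frac{[yz^{-1}\chi_\pi(\cQ,L^{-1})]}{[z\chi_\pi(\EE,\cQ)]}\,\det\big(z\chi_\pi(\cQ\otimes\xi)\big)^{1/2}.
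\]

\subsection{Points}

\begin{proof}[Proof of Theorem \ref{thm:A}]
We use \eqref{eq:ode} with $t=\infty$, so that $\alpha=np$ and $\nu(\alpha)=n$. Consider $\Omega(\II,\cQ,z)$ on $M_v^\ell\times\mathrm{JS}_{np}$.

The two brackets both have rank $n$, and $\chi_\pi(\cQ\otimes\xi)$ has rank zero. So $\Omega$ is a rational function of $z$, regular at $0$ and $\infty$. The class $\chi_\pi(\cQ,L^{-1})$ is the vector bundle dual to $\pi_*(\cQ\otimes L)$, so the numerator has no pole at $z=y$. Thus $z=1$ is the only pole, and
\[
\Res_{u=0}\Omega\,du=\Res_{z=1}\Omega\,\frac{dz}z=\Omega|_{z=\infty}-\Omega|_{z=0}.
\]
By \eqref{eq:bracket}, the right hand side depends on $\II$ only through $c_1(\chi_\pi(\II,\cQ))$.

The families $\FF$ and $\cQ$ are supported in fibrewise codimension at least 2 and 4, so $\ch(\FF^\vee)\ch(\cQ)$ starts in degree 6. By Grothendieck--Riemann--Roch, $c_1(\chi_\pi(\FF,\cQ))=0$. So we may replace $\II$ by $\cO$. Using \eqref{eq:add} and $o_{v+np}=o_v\cdot o_p^n$, we find
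\[
\langle\sJ_{np}\cdot\sM_v^\ell,\Theta\rangle=\mathsf c_n\,\langle\sM_v^\ell,\Theta\rangle,
\]
where $\mathsf c_n\in\Q(y^{1/2})$ does not depend on $v$ or $\ell$.

Equation \eqref{eq:ode} is now a scalar equation, and it gives
\[
\sZ_\bb^{\DT}=\exp\Big(\sum_{n>0}\mathsf c_nq^n/n\Big)\,\sZ_\bb^{\PT_0}
\]
to any given order in $q$, for $m\gg0$. For $\bb=0$ we have $\sZ_0^{\PT_0}=1$, which identifies the exponential with $\sZ_0^{\DT}$.
\end{proof}

\subsection{Curves}

Fix $\bb$ and expand \eqref{eq:brane}. We may sum over all tuples of $k$ classes with weight $1/k!$, letting the operators act in order of increasing slope and breaking ties by the index. Write the $i$th class uniquely as $\alpha_i(j_i)$, with $0\le\mu(\alpha_i)<1$ and $j_i\in\Z$. Put
\[
d_i=d(\alpha_i),\qquad n_i=\chi(\alpha_i)+d_ij_i,\qquad\eta_i=\mu(\alpha_i)+i\varepsilon,
\]
where $\varepsilon>0$ is small. The operators act in increasing order of $j_i+\eta_i$.

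As in the proof of Proposition \ref{prop:all}, finitely many data $(v_1;\alpha_1,\dots,\alpha_k)$ contribute to $\bb$. Fix one of them, and orient the components $-\alpha_i$. Define
\begin{multline}\label{eq:Phi}
\Phi_j=\int_{\sP^{\PT_1}_{v_1}\times\epsilon_{\alpha_1}\times\dots\times\epsilon_{\alpha_k}}\Theta(\II)\prod_i\Omega(\II,\cQ_i(j_i),z_i)\\
\times\prod_{i<l}\big[z_lz_i^{-1}\chi_\pi(\cQ_i(j_i),\cQ_l(j_l))\big]\ \prod_i\frac{dz_i}{z_i}.
\end{multline}
Each factor indexed by $i<l$ is symmetric in $i$ and $l$, since its argument has rank zero. By \eqref{eq:add} and Proposition \ref{prop:wall}(3), our datum contributes $\pm q^{\chi(v_1)}S^+/k!$ to $\sZ_\bb^{\PT_0}$, where
\[
S^+=\sum_{j\in\Z^k}q^{\sum n_i}\Res^+\Phi_j.
\]
Here $\Res^+$ is the iterated residue at $z_i=1$, taken in increasing order of $j_i+\eta_i$. The sign compares the product of the orientations with the chosen one. It does not depend on $j$, by Lemma \ref{lem:point}.

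We also define
\[
S^-=(-1)^k\sum_{j\in\Z^k}q^{\sum n_i}\Res^-\Phi_j,
\]
where $\Res^-$ is the iterated residue at $z_i=y$, taken in decreasing order of $j_i+\eta_i$.

\begin{proposition}\label{prop:key}
If $(L,\xi)$ is even, then $S^+$ and $S^-$ are the expansions at $q=0$ and $q=\infty$ of the same rational function. At each of its poles $q\neq0,\infty$, one of $qy^{\pm1/2}$ is a root of unity.
\end{proposition}

\begin{proof}
Change coordinates to
\[
x_i=\frac{[y/z_i]}{[z_i]},\qquad z_i=\frac{x_i+y^{1/2}}{x_i+y^{-1/2}}.
\]
The points $z=1,y,0,\infty$ become $x=\infty,0,-y^{1/2},-y^{-1/2}$.

Let $\beta_i$ be the curve class of $\alpha_i$. The numerator and denominator of $\Omega(\II,\cQ_i(j_i),z_i)$ have ranks $n_i+L\cdot\beta_i$ and $n_i$. By \eqref{eq:bracket}, the form $\Phi_j$ is therefore
\begin{equation}\label{eq:prefactor}
\prod_ix_i^{n_i}\,[y/z_i]^{L\cdot\beta_i}\,z_i^{\xi\cdot\beta_i/2}\,\frac{dz_i}{z_i}
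\end{equation}
times a rational function with poles only along $z_i=1$, $z_i=y$ and $z_i=z_l$. That function is polynomial in $j$. Indeed, the Chern characters involved are polynomial in $j$, and we integrate over a fixed cycle.

By evenness, \eqref{eq:prefactor} is rational. So $\Phi_j$ is a finite linear combination, with coefficients independent of $j$, of forms
\[
P(j)\,g(x)\prod_ih_i(x_i)\,x_i^{n_i}\,\frac{dx_i}{x_i}.
\]
Here $P$ is a polynomial, $g\in R_k$ is homogeneous of degree zero, and $h_i$ is rational with poles in $\{0,\infty,-y^{\pm1/2}\}$. It suffices to treat one such form.

Let $\sum_ah_i^+(a)x^{-a}$ and $\sum_ah_i^-(a)x^{-a}$ be the expansions of $h_i$ at $\infty$ and at $0$. In $\Res^+$, the variable with the smallest $j_i+\eta_i$ is closest to $\infty$. In $\Res^-$, the variable with the largest $j_i+\eta_i$ is closest to $0$. \emph{In both cases $g$ is expanded by $\iota_{j+\eta}$.} Moreover $\Res^+=(-1)^k\CT$ and $\Res^-=\CT$.

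Since $g$ has degree zero, only exponents with $\sum a_i=\sum n_i$ contribute. Hence
\begin{equation}\label{eq:Spm}
S^\pm=(-1)^k\sum_{a\in\Z^k}\kappa\big(a_1-\chi(\alpha_1),\dots,a_k-\chi(\alpha_k)\big)\prod_ih_i^\pm(a_i)\,q^{a_i},
\end{equation}
where $\kappa$ is the function of Lemma \ref{lem:lattice}.

By that lemma, the coefficient $\kappa(\cdots)$ in \eqref{eq:Spm} is a finite linear combination of functions $\prod_i\omega_i^{a_i}a_i^{b_i}$, with $\omega_i$ roots of unity. For such a function, the sums in \eqref{eq:Spm} are the expansions at $q=0$ and $q=\infty$ of
\begin{equation}\label{eq:answer}
\prod_i\Big(q\frac{d}{dq}\Big)^{b_i}h_i\Big(\frac1{\omega_iq}\Big).
\end{equation}
This is rational, with poles as claimed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
For even $(L,\xi)$, rationality and the location of the poles follow from Proposition \ref{prop:key}.

Suppose also that $L\cdot C+|\xi\cdot C|<0$ for all curves. Then \eqref{eq:prefactor} is regular at $z_i=0$ and $z_i=\infty$. So we may take the $h_i$ to be Laurent polynomials, and then \eqref{eq:answer} is a Laurent polynomial.

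Without evenness, the computation of $S^+$ is unchanged, except that $h_i$ acquires a factor $z_i^{1/2}$ whenever $L\cdot\beta_i+\xi\cdot\beta_i$ is odd. This factor is a power series in $x_i^{-1}$ and is algebraic. So \eqref{eq:answer} is algebraic.
\end{proof}

\begin{remark}\label{rmk:odd}
Let $X$ be a general sextic, let $L$ be the hyperplane bundle, let $\xi=0$, and let $\beta$ be the class of a line. Only $k=1$ occurs. So $\sZ_\beta^{\PT_0}$ is a combination, with rational functions as coefficients, of the square roots $\big((1+\omega qy^{1/2})/(1+\omega qy^{-1/2})\big)^{1/2}$. A non-zero combination of these is not rational.

The coefficient of $q$ is an integral over the smooth connected curve of lines in $X$. It equals $\pm\frac12(y-y^{-1})$ times the Pl\"ucker degree of that curve. Hence $\sZ_\beta^{\PT_0}$ is not rational.
\end{remark}

\subsection{The anti-brane}

It remains to interpret $S^-$. For a family $\JJ$ of rank $-1$, write $\BB=\JJ+L^{-1}$ in $K$-theory, and put
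\[
\Psi(\II,\JJ)=\Theta(\II)\,\std(-\chi_\pi(\JJ,\JJ))\,\big[y\chi_\pi(\II,\BB)\big]\,\det\big(-y\chi_\pi(\BB\otimes\xi)\big)^{1/2}.
\]

\begin{proof}[Proof of Theorem \ref{thm:C}]
We pair $\Psi$ with the product of $\sP_{v_1}^{\PT_1}$ and each side of \eqref{eq:antibrane}.

On the left hand side, $\JJ=\sD(\II_2\otimes L)$, where $\II_2=[\cO\to\FF_2]$ is the universal stable pair of some class $v_2\in\beta$. So $\BB=\FF_2^\vee\otimes L^{-1}$. Since $\FF_{12}=\FF_1+\II_1\otimes\FF_2$, we have
\[
[y\chi_\pi(\FF_1,L^{-1})]\,[y\chi_\pi(\II_1,\BB)]=[y\chi_\pi(\FF_{12},L^{-1})].
\]
By Serre duality, the determinant in $\Psi$ is $y^{\xi\cdot\beta/2}\det(\chi_\pi(\FF_2\otimes\xi^*))^{1/2}$. So with the orientations $o_{v_1}$ and $\sD(o_{v_2}\otimes L)$, the pairing is $y^{\xi\cdot\beta/2}N_{v_1,v_2}$.

On the right hand side, we expand as before, now breaking ties in the opposite order. We must substitute $\JJ=-L^{-1}-\sum_iw_i\cQ_i(j_i)$ and take residues at $w_i=1$. Put $z_i=yw_i$. By \eqref{eq:Ahat}, the integrand is that of \eqref{eq:Phi}, except that the numerator of the $i$th factor $\Omega$ is replaced by
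\[
\big[w_i\chi_\pi(L^{-1},\cQ_i(j_i))\big]=(-1)^{n_i+L\cdot\beta_i}\big[yz_i^{-1}\chi_\pi(\cQ_i(j_i),L^{-1})\big].
\]
The classes $\alpha_i(j_i)$ add up to the class $v_2^*$ of $(F_2\otimes L)^D$, which lies in $\beta$. Hence
\[
\sum_in_i=-\chi(v_2)-L\cdot\beta,
\]
and the signs just found multiply to $(-1)^{\chi(v_2)}$. The $k$ operators in \eqref{eq:antibrane} give the sign $(-1)^k$ in $S^-$.

We now compare orientations. Write $o_{v_2}=o_0\cdot o'$, where $o'$ orients the component $-v_2$, and put $o^*=\sD(o'\otimes L)$. By \eqref{eq:Dor},
\[
\sD(o_{v_2}\otimes L)=(-1)^{\chi(v_2)}\,\sD(o_0\otimes L)\cdot o^*.
\]
This cancels the sign from the previous paragraph. So $y^{\xi\cdot\beta/2}N_{v_1,v_2}$ is the sum of the terms $(-1)^k\Res^-\Phi_j/k!$ with $\sum\alpha_i(j_i)=v_2^*$, where the $\alpha_i(j_i)$ are oriented so that their product is $o^*$. Define $\sigma=\pm1$ by
\begin{equation}\label{eq:sigma}
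o_{v_1}\cdot o^*=\sigma\,o_{v_1+v_2^*}.
\end{equation}
Adding a point to $v_1$ multiplies both orientations by $o_p$. By Lemma \ref{lem:point}, adding a point to $v_2$ multiplies both by $o_p^{-1}$. So $\sigma$ depends only on $\bb_1$ and $\beta$.

It follows that the series in the theorem is the sum of the terms $\pm q^{\chi(v_1)}S^-/k!$, over the same finite set of data and with the same signs as in the expression for $\sZ^{\PT_0}_\bb$. Proposition \ref{prop:key} completes the proof.
\end{proof}

If $\bb$ is a curve class, only $v_1=0$ contributes, and $N_{0,v_2}$ is $N^{\PT_0}_{v_2}$ with $\xi$ replaced by $\xi^*$. This gives the functional equation.

\subsection{Reduced invariants}\label{sec:red}

Fix $\gamma$ and a holomorphic volume form $\omega_X$. Following \cite{BKP1}, choose a maximal subspace $H\subset H^1(X,T_X)$ on which the form
\[
(h,h')\mapsto\int_X\iota_h\iota_{h'}\gamma\cup\omega_X
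\]
is non-degenerate, and orient it. Contraction with the Atiyah class gives a map $c_E\colon H[-1]\to\TT_E$, whose adjoint is the semiregularity map. For a pair $I$ with $\ch_2(F)=\gamma$, the form on $\TT_I$ restricts to a non-zero multiple of the form above \cite{BKP1}. So
\[
\TT_I=\TT_I^{\mathrm{red}}\oplus H[-1].
\]
When $\TT_I^{\mathrm{red}}$ has even rank, it defines the reduced class of \cite{BKP1}, of dimension $\chi(v)-\frac12\gamma^2+\frac12\dim H$. We define reduced invariants by integrating $\Theta$ over this class.

\begin{theorem}
Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C} hold with reduced classes on the moduli spaces of pairs with $\ch_2(F)=\gamma$. The series $\sZ_0^{\DT}$ and the spaces of curves $P_{v_2}^{\PT_0}$ keep their ordinary virtual classes.
\end{theorem}

\begin{proof}
By Pridham's theorem \cite{Pri}, semiregularity maps annihilate all obstructions to deforming a perfect complex on the fixed variety $X$. So on the stacks $\fM_v^t$ and $\fN_\alpha$, the composition $H^\vee[1]\to\TT^\vee\to\tau^{\ge-1}\mathbb L$ vanishes. The intrinsic normal cone of $\fM_v^t$ therefore lies in the reduced summand, and $\TT_I^{\mathrm{red}}$ is a CY4 structure.

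For a family $B$ of shifted small sheaves, $c_B$ is traceless and $c_B^\dagger c_B=0$. Indeed, these maps are given by the relative classes $\ch_1(B)$ and $\ch_2(B)$ in Hodge cohomology, which vanish because $B$ is supported in fibrewise codimension $\ge3$. We have just seen that $c_B^\dagger$ kills the Atiyah class along the base. So formula \eqref{eq:isometry}, applied to the new maps $c_E$ and $c_B$, proves Lemma \ref{lem:split} with $\TT^{\mathrm{red}}$ on the rank one complexes.

Proposition \ref{prop:rec} follows, with the same classes $\sJ_\alpha$. The remaining arguments use only this recursion and the fact that the virtual dimension is $\chi(v)$ plus a constant depending on $\gamma$.
\end{proof}

\end{document}
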